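\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\out}{\mathrm{out}}

\begin{document}
\title{Cutoff for Brownian bees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brownian bees are $N$ Brownian particles in $\R^d$ which branch at rate one, the particle furthest from the origin being deleted at each branching. We prove that this Brunet--Derrida system has a cutoff in total variation in every dimension. Over starting configurations in a ball of radius $K_N$, the mixing time is asymptotic to $K_N/\sqrt2+\log N/(2\gamma_d)$, where $\gamma_d$ is explicit and $\gamma_1=3$. For bounded $K_N$ the error is $O(\log\log N)$. We also prove geometric ergodicity at a rate independent of $N$. The main step shows that two swarms which differ in $k$ particles can be made identical, except with probability about $k/\sqrt N$.
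\end{abstract}

\maketitle

\section{Introduction}

The \emph{Brownian bees} are the following system of $N$ particles in $\R^d$. Each particle performs a standard Brownian motion and splits in two at rate one, independently of the others. Whenever a particle splits, the particle furthest from the origin is deleted. We do not label the particles, so the state $X_t$ at time $t$ is a \emph{configuration}: a point measure $x=\sum_{i=1}^N\delta_{x_i}$. We write $P_t(x,\cdot)$ for the transition kernel and call $M(x):=\max_i|x_i|$ the \emph{edge} of $x$.

Berestycki, Brunet, Nolen and Penington \cite[Theorem 1.2]{BBNP} proved that for all large $N$ there is a unique invariant law $\pi=\pi_N$, and that $\|P_t(x,\cdot)-\pi\|\to0$ as $t\to\infty$ for every $x$. Here $\|\cdot\|$ is total variation distance. (Their normalization multiplies lengths by $\sqrt2$ and leaves times unchanged.) Addario-Berry, Lin and Tendron \cite{ALT} proved Harris recurrence for the barycentric version of the model, and predicted that its large-$N$ equilibrium profile is that of the Brownian bees. Neither ergodic theorem says how long a large swarm takes to reach equilibrium. We answer this question for the Brownian bees.

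Let $\alpha$ and $\beta$ be the first positive zeros of the Bessel functions $J_{d/2-1}$ and $J_{d/2}$, and set
\[
R:=\frac{\alpha}{\sqrt2},\qquad \gamma=\gamma_d:=\frac{\beta^2}{\alpha^2}-1 .
\]
Thus $\gamma_1=3$, $\gamma_2\approx1.54$ and $\gamma_3\approx1.05$. The radius $R$ is the limiting edge found in \cite{BBNP}. For $\epsilon\in(0,1)$ and $K\ge0$ let
\[
\tmix(\epsilon,K):=\inf\Big\{t\ge0:\ \sup_{M(x)\le K}\|P_t(x,\cdot)-\pi\|\le\epsilon\Big\}.
\]

\begin{thm}\label{thm:cutoff}
For every $d\ge1$ there is $C=C(d)$ such that, for all $K\ge0$ and $\epsilon\in(0,1)$ and all sufficiently large $N$,
\[
\Big|\tmix(\epsilon,K)-\frac{\log N}{2\gamma}\Big|\le C\log\log N .
\]
\end{thm}

The location does not depend on $\epsilon$, so the distance to equilibrium falls from nearly $1$ to nearly $0$ within a window of length $O(\log\log N)$. For example, one-dimensional bees released at the origin reach equilibrium at time $\frac16\log N$. The next two results cover all times and all starting configurations.

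\begin{thm}\label{thm:uniform}
There is $C=C(d)$ with the following property. Fix $g\in(0,\gamma)$ and $v\in(0,\sqrt2)$. For all sufficiently large $N$, all configurations $x$ and all $t\ge0$,
\[
\|P_t(x,\cdot)-\pi\|\le(\log N)^C\sqrt N\,\exp\big(-g\,(t-M(x)/v)\big).
\]
\end{thm}

\begin{thm}\label{thm:far}
For every $\epsilon\in(0,1)$ and every sequence $K_N\ge0$, as $N\to\infty$,
\[
\tmix(\epsilon,K_N)=(1+o(1))\Big(\frac{K_N}{\sqrt2}+\frac{\log N}{2\gamma}\Big).
\]
\end{thm}

By Theorem \ref{thm:far}, none of the constants $\gamma$, $\sqrt2$ and $1/2$ (the power of $N$) in Theorem \ref{thm:uniform} can be improved. Our proofs do not cover the barycentric model; Section \ref{sec:open} explains what is missing.

\subsection{Two couplings of Brownian bees, and some notation}\label{sub:couplings}

We write $B(r)$ for the closed ball of radius $r$ about the origin, $x(f):=\sum_if(x_i)$, and $o:=N\delta_0$. Let $D(x,y)$ be the mass of $(x-y)^+$. This is the least number of particles one must move to turn $x$ into $y$. We write $x\preceq y$ if $x(B(r))\ge y(B(r))$ for all $r$. A radial function is also regarded as a function of the radius. Throughout,
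\[
\ell:=\log N,\qquad \eta:=1/\ell .
\]
Constants $c,C>0$ depend only on $d$ unless we say otherwise, and may change from line to line. Statements are for $N$ sufficiently large, where the threshold may depend on every fixed parameter. An event holds \emph{with overwhelming probability} (w.o.p.) if, for each fixed $A$, it fails with probability at most $N^{-A}$, uniformly over the starting configurations in question.

\medskip\noindent\textbf{The common-tree coupling.}
Attach an independent branching Brownian motion (BBM) without selection, which we call a \emph{tree}, to each point of $x$. The bees are a function of these trees: at each branching of a living particle, the living particle of largest norm is declared dead, together with its future descendants. Almost surely the only ties are between two newborn siblings, and then we delete the second.

Now let $x=z+x'$ and $y=z+y'$, where $x'$ and $y'$ have $k$ points each. Attach independent trees to the points of $z$, $x'$ and $y'$, and build processes $X$ and $Y$ from $x$ and $y$ with these trees. A particle is \emph{shared} if it is alive in both, and a \emph{defect} if it is alive in exactly one. If there are $2k_t$ defects at time $t$, then $D(X_t,Y_t)\le k_t$. Defects change in two ways.
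\begin{itemize}
\item[(i)] \emph{A shared particle branches.} If the two systems delete different particles, the further of these is a defect, and it disappears. The nearer one is either a defect, which also disappears, or a shared particle, which becomes a defect. So a defect is replaced by one of smaller norm, or two defects disappear.
\item[(ii)] \emph{A defect branches.} This creates at most two additional defects.
\end{itemize}
Hence $k_t$ is dominated by a Yule process of rate $2$, and
\begin{equation}\label{eq:yule}
\bE k_t\le ke^{2t},\qquad \bE k_t^2\le2k^2e^{4t}.
\end{equation}

\medskip\noindent\textbf{The radial coupling.}
If $x\preceq y$, we can arrange the particles in $N$ pairs $(x_i,y_i)$ with $|x_i|\le|y_i|$. Different pairs are driven by independent noises, and there are three types.
\begin{itemize}
\item A \emph{radial} pair has $|x_i|<|y_i|$. Its members move independently until their norms agree.
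\item An \emph{angular} pair has $|x_i|=|y_i|$ and $x_i\ne y_i$. Its members move as mirror images in the hyperplane which bisects them, until they meet. This hyperplane contains the origin, so the norms stay equal.
\item A \emph{matched} pair has $x_i=y_i$. Its members move together.
\end{itemize}
Each pair is duplicated at rate one. Among the resulting $N+1$ pairs, let $b$ maximize $|x_b|$, with ties broken by the largest $|y_b|$. If $b$ also maximizes $|y_b|$, delete pair $b$. Otherwise let $a$ maximize $|y_a|$, so that
\begin{equation}\label{eq:repair}
|x_a|<|x_b|\le|y_b|<|y_a|.
\end{equation}
Delete $x_b$ and $y_a$, and form the pair $(x_a,y_b)$. In effect, pair $b$ is deleted, and the outer member of the radial pair $a$ moves inward while that pair stays radial.

Each coordinate is a system of Brownian bees, and $X_t\preceq Y_t$ for all $t$. Deletions never increase the number of unmatched pairs. We may also put some of the $y_i$ at a point $\infty$, where they stay and branch. The other particles of $Y$ then form a BBM without selection for as long as there are fewer than $N$ of them.

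\medskip\noindent\textbf{Eigenfunctions.}
Let $\Phi(r):=\Gamma(d/2)(2/r)^{d/2-1}J_{d/2-1}(r)$ be the radial solution of $\Delta\Phi=-\Phi$ with $\Phi(0)=1$. It satisfies $|\Phi|\le1$ and $\Phi(\alpha)=0$. Its derivative is negative on $(0,\beta)$, with simple zeros at $0$ and at $\beta>\alpha$. For $\rho>0$ let $U_\rho$ be the probability density on $B(\rho)$ proportional to $\Phi(\alpha|z|/\rho)$, so that $\frac12\Delta U_\rho=-(R/\rho)^2U_\rho$. Let
\[
\Psi_\rho(z):=-\Phi\big(\beta\min(|z|/\rho,1)\big),\qquad\lambda_\rho:=(1+\gamma)R^2/\rho^2 ,
\]
and let $\psi_\rho\ge0$ be the radial derivative of $\Psi_\rho$. Then $\Psi_\rho$ is $C^1$, $\Psi_\rho(\rho)>0$, and
\begin{gather}
\tfrac12\Delta\Psi_\rho=-\lambda_\rho\Psi_\rho+\lambda_\rho\Psi_\rho(\rho)\one_{\{|z|\ge\rho\}}\quad\text{a.e.},\label{eq:eigen}\\
c\,r(\rho-r)\le\rho^3\psi_\rho(r)\le C\,r(\rho-r)\quad\text{for }0\le r\le\rho.\label{eq:psi}
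\end{gather}
By It\^o's formula,
\begin{equation}\label{eq:mart}
X_t(\Psi_\rho)-\int_0^t\Big[X_s\big(\tfrac12\Delta\Psi_\rho+\Psi_\rho\big)-N\Psi_\rho(M(X_s))\Big]ds\quad\text{is a martingale.}
\end{equation}

\subsection{Overview of the proof}

After a time of order $\log\log N$, the edge stays within $\eta$ of $R$. In the radial coupling, the members of a radial pair then behave like Brownian motions reflected at $\partial B(R)$. An angular pair behaves like a Brownian motion killed on leaving half of $B(R)$. The relevant eigenfunctions are $\Psi_R$ and its directional derivatives, and both have eigenvalue $1+\gamma$. Pairs also branch at rate one, so about $Ne^{-\gamma t}$ unmatched pairs remain at time $t$.

Waiting for the last of them would take time $\gamma^{-1}\log N$, twice the right answer. Instead we stop when slightly fewer than $\sqrt N$ remain, and hide them in the fluctuations of the swarm. Over a short time, a positive fraction of the particles neither branch nor approach the edge. Such \emph{quiet} particles have no influence on selection, so given everything else their positions are independent. Moving one of them changes the law of the unlabelled configuration by about $N^{-1/2}$. In each period of length $O(\eta^2)$ we can therefore erase a fixed fraction of the defects. After $O(\log N)$ periods, which take total time $o(1)$, none is left.

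For the lower bound we use the statistic $X_t(\Psi_{R-\eta})$. Its mean differs from the equilibrium mean by about $Ne^{-\gamma t}$. The contraction estimate shows that its variance is about $N$.

\subsection{Related work}

Branching systems with selection of this kind go back to Brunet, Derrida, Mueller and Munier \cite{BDMM}. The speed and fluctuations of the one-dimensional front are studied in \cite{BG,Mai}, and multidimensional versions in \cite{BZ}. The closest work to ours is \cite{BBNP}, with its companion \cite{BBNP2}. It identifies the hydrodynamic limit of the bees and proves that the equilibrium density tends to $U_R$. The monotonicity of the particle norms and the iteration in Lemma \ref{lem:hydro} come from that paper and from De Masi, Ferrari, Presutti and Soprano-Loto \cite{DFPS}. We reprove the versions we need. Linearized fluctuations of the one-dimensional bees were studied non-rigorously in \cite{SSM}.

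We know of no earlier determination of the order of the mixing time of the bees. For Fleming--Viot systems, where the killing mechanism is prescribed rather than set by the extreme particle, convergence rates uniform in $N$ are obtained under various hypotheses in \cite{CT,JM}, and uniform-in-time weak convergence with hard killing in \cite{CCJS}. Corujo \cite{Cor} proved cutoff for a neutral Moran model.

The plan of contracting to the scale of the fluctuations and then changing the coupling is familiar from \cite{LLP,Lac,CLL,BBL}, and the lower bound follows Wilson's approach \cite{Wil}. We also use mirror coupling \cite{LR}, concave functions of the distance as in \cite{Ebe}, and Nummelin splitting \cite{Num}. The new ingredients are the weight function of Section \ref{sub:contraction}, which controls radial and angular disagreements together at the sharp rate, and the hiding argument of Section \ref{sub:hiding}.

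\subsection{Outline of the paper}

Section \ref{sec:main} states two estimates on the edge and derives the three theorems from them. Section \ref{sec:tech} proves these estimates. Section \ref{sec:open} lists open questions, and the Appendix contains three elementary facts.

\section{Construction of the coupling and the proofs of Theorems \ref{thm:cutoff}--\ref{thm:far}}\label{sec:main}

\subsection{Two estimates on the edge}

The first estimate says that a distant swarm returns at any speed below $\sqrt2$.

\begin{prop}\label{prop:return}
Fix $v\in(0,\sqrt2)$ and $\vartheta>0$. There is $T_*=T_*(d,v)>0$ such that the following hold for every $K\ge2T_*$, every $A$, and all large $N$, where $L(x):=e^{\vartheta M(x)}\one_{\{M(x)>K\}}$.
\begin{itemize}
\item[(a)] If $M(x)>K$, then $\bE_xe^{\vartheta M(X_{T_*})}\le e^{\vartheta(M(x)-vT_*)}$.
\item[(b)] If $M(x)\le K$, then $\bE_xL(X_{nT_*})\le N^{-A}$ for all integers $n\ge0$. Also $\pi(L)\le N^{-A}$.
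\end{itemize}
\end{prop}

Except in the proofs of this proposition and of Theorem \ref{thm:uniform}, $T_*$ corresponds to $v=1$. When proving a statement about all $x$ with $M(x)\le K$, we may and do assume $K\ge\max(2T_*,R)$.

Let $\delta:=6\sqrt d\,\eta$. Let $\cC$ be the set of half-open cubes of the grid $\eta\mathbb Z^d$ whose closure meets $B(R-\delta)$. Join two cubes of $\cC$ by a \emph{link} if they share a face. Moving a cube towards a coordinate hyperplane keeps it in $\cC$, so this graph is connected and has diameter at most $C/\eta$. Call $x$ \emph{dense} if each cube of $\cC$ contains at least $\eta^{d+2}N$ of its points, and put
\[
q(x):=\bP_x\Big(\sup_{0\le s\le1}|M(X_s)-R|>\eta\Big)+\one_{\{x\text{ is not dense}\}}.
\]

\begin{prop}\label{prop:edge}
There is $C_0=C_0(d)$ such that, with $T:=C_0\log\log N$, the following holds for all $K$ and $A$ and all large $N$. If $M(x)\le K$ and $t\ge T$, then $\bE_xq(X_t)\le N^{-A}$. Also $\pi(q)\le N^{-A}$.
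\end{prop}

Both propositions are proved in Section \ref{sec:tech}. Note that $e^{CT}$ is a power of $\ell$.

\subsection{Contraction at the sharp rate}\label{sub:contraction}

\begin{prop}\label{prop:contract}
Fix $K$ and $A$. Let $x\preceq y$ with $M(y)\le K$, and start the radial coupling from a pairing with $k$ unmatched pairs. Then for $0\le t\le A\ell$,
\[
\bE D(X_t,Y_t)\le\ell^C\,k\,e^{-\gamma t}.
\]
\end{prop}

\begin{proof}
Assume $k\ge1$, and let $n_t\ge D(X_t,Y_t)$ be the number of unmatched pairs. Only branching increases $n_t$, so $\bE n_t\le ke^t$. This suffices for $t\le T$.

Let $\tau:=\inf\{s\ge T:M(Y_s)>R+\eta\}$. By Proposition \ref{prop:edge}, $\tau>A\ell$ w.o.p. During $[T,\tau)$ all particles of both systems lie in $B(R+\eta)$. Put $\rho:=R+2\eta$, and write $\Psi,\psi,\lambda$ for $\Psi_\rho,\psi_\rho,\lambda_\rho$. Then $1+\gamma-C\eta\le\lambda\le1+\gamma$.

To an unmatched pair $(z,z')$ in $B(R+\eta)$ we attach two positive numbers:
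\[
\begin{array}{lll}
\text{radial pair:}&h:=|z'|^2-|z|^2,&f:=\Psi(z')-\Psi(z);\\[2pt]
\text{angular pair:}&h:=|z-z'|,&f:=h\,\psi(|z|)/|z|.
\end{array}
\]
In both cases \eqref{eq:psi} gives $c\eta h\le f\le C$. Until the pair changes type or is affected by a branching event, the following two statements hold.

First, $f$ has drift $-\lambda f$. For a radial pair this is \eqref{eq:eigen}. For an angular pair, the unit vector $\mathbf n:=(z-z')/h$ is constant in time, $h=2\,\mathbf n\cdot z$, and $f=2\,\mathbf n\cdot\nabla\Psi(z)$. A directional derivative of $\Psi$ is an eigenfunction in $B(\rho)$ with the same eigenvalue.

Second, $h$ is a local martingale. Its quadratic variation grows at rate $4(|z|^2+|z'|^2)\ge4h$ for a radial pair, and at rate $4$ for an angular pair.

Let $h_0:=1/(1+\gamma)$ and define
\[
\chi(h):=1+\frac h{h_0}\Big(1+\log\frac{h_0}h\Big)\quad\text{for }0<h\le h_0,\qquad\chi(h):=2\quad\text{for }h\ge h_0 .
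\]
This function is nondecreasing and $C^1$ on $(0,\infty)$, it takes values in $[1,2]$, and $\chi''(h)=-1/(h_0h)$ for $h<h_0$. So for either type of pair, $\chi(h)$ has drift at most $-2/h_0\le-\lambda\chi(h)$ when $h<h_0$, and drift zero when $h>h_0$. Set
\[
\omega:=\chi(h)+C_1\eta^{-2}f,
\]
with $C_1$ so large that $C_1\eta^{-1}f\ge2\lambda$ whenever $h\ge h_0$. Considering $h<h_0$ and $h\ge h_0$ separately, we see that $\omega$ has drift at most $-(\lambda-\eta)\omega$. Moreover $1\le\omega\le\Omega$ for a constant $\Omega\le C\eta^{-2}$.

Give weight $\Omega\omega$ to a radial pair, $\omega$ to an angular pair, and $0$ to a matched pair. Let $\Sigma_t$ be the total weight, so that $n_t\le\Sigma_t\le\Omega^2n_t$. A change of type does not increase the weight, since a radial pair weighs at least $\Omega$ and an angular pair at most $\Omega$. A deletion does not increase $\Sigma_t$ either: it removes one pair and, by \eqref{eq:repair}, may decrease both $h$ and $f$ for one radial pair. Branching duplicates each weight at rate one. Hence, by localization and Fatou's lemma,
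\[
e^{(\lambda-\eta-1)t}\,\Sigma_t\,\one_{\{t<\tau\}},\qquad t\ge T,
\]
is a supermartingale. For $T\le t\le A\ell$ we obtain
\[
\bE n_t\le\Omega^2\,ke^T\,e^{-(\gamma-C\eta)(t-T)}+N\,\bP(\tau\le A\ell).
\]
Since $\eta t\le A$, this is at most $\ell^Cke^{-\gamma t}$.
\end{proof}

\subsection{Hiding the remaining defects}\label{sub:hiding}

\begin{prop}\label{prop:hide}
Fix $A>0$. Let $(X_0,Y_0)$ be a random pair of configurations. Suppose that the bees started from them satisfy $\bE q(X_t)\le N^{-A}$ and $\bE q(Y_t)\le N^{-A}$ for all $t\ge0$. Then the laws of $X_1$ and $Y_1$ are at total variation distance at most
\[
\ell^CN^{-1/2}\,\bE D(X_0,Y_0)+N^{2-A}.
\]
\end{prop}

The proof alternates two steps. The first moves most defects away from the edge. Write $D^{\out}(x,y)$ for the mass which $|x-y|$ gives to the complement of $B(R-\delta)$, and let $u:=1600\delta^2$.

\begin{lem}\label{lem:away}
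Let $D(x,y)=k$. There is a coupling of $P_u(x,\cdot)$ and $P_u(y,\cdot)$ such that
\[
\bE D(X_u,Y_u)\le e^{2u}k,\qquad\bE D^{\out}(X_u,Y_u)\le k/4+2N\big(q(x)+q(y)\big).
\]
\end{lem}

\begin{proof}
Use the common-tree coupling with $2k$ initial defects. The first bound is \eqref{eq:yule}. Let $\tau$ be the first time at which either edge exceeds $R+\eta$, so that $\bP(\tau\le u)\le q(x)+q(y)$. For $|z|\le R+\eta$ and $0\le s\le u$ put
\[
\sigma:=\frac{(R+\eta)^2-|z|^2}{2(R+\eta)},\qquad\theta:=4\delta^2+u-s,\qquad\varphi(s,z):=\frac{4\delta}{\sqrt\theta}\,e^{-\sigma^2/(2\theta)} .
\]
Then $\varphi$ is nondecreasing in $|z|$, $0\le\varphi\le2$, and $\varphi(0,\cdot)\le1/10$. If $|z|>R-\delta$, then $\sigma\le2\delta$, and so $\varphi(u,z)\ge2e^{-1/2}>1$. We have $\partial_s\varphi=-\frac12\varphi_{\sigma\sigma}$, $|\nabla\sigma|^2=1-2\sigma/(R+\eta)$ and $|\Delta\sigma|\le C$. Therefore
\[
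\big|\partial_s\varphi+\tfrac12\Delta\varphi\big|\le C\big(|\sigma\varphi_{\sigma\sigma}|+|\varphi_\sigma|\big)\le C\delta/\theta\le C/\delta .
\]
Consider the sum of $\varphi(s,\cdot)$ over the defects, up to time $\tau$. Events of type (i) in Section \ref{sub:couplings} do not increase it. Events of type (ii) occur at rate $2k_s$ and increase it by at most $4$. Consequently
\[
\bE\big[D^{\out}(X_u,Y_u);\,\tau>u\big]\le\frac{2k}{10}+\frac C\delta\int_0^u\bE k_s\,ds\le\Big(\frac15+C\eta\Big)k\le\frac k4 .
\]
On $\{\tau\le u\}$ we use $D^{\out}\le2N$.
\end{proof}

The second step erases a fixed fraction of the defects which are away from the edge.

\begin{lem}\label{lem:erase}
There is $p=p(d)\in(0,1)$ with the following property. Let $D(x,y)=k$. There are a coupling $(X',Y')$ of $P_{\eta^2}(x,\cdot)$ and $P_{\eta^2}(y,\cdot)$, and an event $\cE$, such that
\begin{align*}
\bP(\cE)&\le\ell^CN^{-1/2}k+q(x)+q(y),\\
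\bE\big[D(X',Y');\cE^c\big]&\le\big(e^{2\eta^2}-p^2\big)k+p^2D^{\out}(x,y)+N\big(q(x)+q(y)\big).
\end{align*}
\end{lem}

\begin{proof}
The case $k=0$ is trivial. If $k>\sqrt N$ or $x$ is not dense, take $\cE$ to be the whole space. In the remaining case we start from the common-tree coupling with $2k$ initial defects, and modify it at the final time.

\emph{Quiet particles.} Choose $m_0\ge k-D^{\out}(x,y)$ disjoint pairs of defects in $B(R-\delta)$, each with one member from $x$ and one from $y$. The \emph{target} of a chosen defect is the cube of $\cC$ which contains it. For each link $\{Q,Q'\}$, choose $n:=\lfloor\eta^{d+2}N/(4d)\rfloor$ shared particles in $Q\cup Q'$. Call them the \emph{helpers} of that link, and give them the target $Q\cup Q'$. Different links can be given different helpers, because $x$ is dense, $k\le\sqrt N$, and each cube belongs to at most $2d$ links.

The target of a particle at $z$ lies within distance $2\sqrt d\,\eta$ of $z$. Consider Brownian motion started at $z$ and killed at distance $3\sqrt d\,\eta$ from $z$. By scaling, its density at time $\eta^2$ is at least $c\eta^{-d}$ on the target. So for a constant $p=p(d)\in(0,1)$, the law of the particle's tree on $[0,\eta^2]$ can be written as $p\nu+(1-p)\nu'$, where $\nu,\nu'$ are probability measures and under $\nu$:
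\begin{itemize}
\item there is no branching;
\item the path stays within $3\sqrt d\,\eta$ of $z$, and hence in $B(R-2\eta)$;
\item the endpoint is uniform on the target.
\end{itemize}
Generate the tree of each helper and each chosen defect by first tossing an independent coin to decide between $\nu$ and $\nu'$. Call the particle \emph{quiet} if $\nu$ is selected.

Let $m$ be the number of chosen pairs with both members quiet, so that $\bE m=p^2m_0$. Let $\cQ$ consist of these $2m$ defects and all the quiet helpers. Let $\cH$ be the $\sigma$-field generated by all the coins and all the trees not in $\cQ$. Given $\cH$, the endpoints of the trees in $\cQ$ are independent and uniform on their targets.

\emph{Quiet particles do not affect selection.} Let $\hat X$ and $\hat Y$ be the systems, with a smaller number of particles, obtained by running the selection rule on the trees of $x$ and of $y$ which are not in $\cQ$. Both are $\cH$-measurable. As long as $M(X_s)\ge R-\eta$, no member of $\cQ$ is deleted from $X$, and none ever branches. By induction over branching events, during that time $X$ is the sum of $\hat X$ and its members of $\cQ$, and $M(X_s)=M(\hat X_s)$. Conversely, this decomposition persists as long as $M(\hat X_s)\ge R-\eta$. The same is true of $Y$. Hence the event
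\[
\cA:=\{M(X_s)\ge R-\eta\text{ and }M(Y_s)\ge R-\eta\text{ for all }s\le\eta^2\}
\]
belongs to $\cH$. Also $\bP(\cA^c)\le q(x)+q(y)$. On $\cA$ we have
\[
X_{\eta^2}=\hat X_{\eta^2}+\Xi,\qquad Y_{\eta^2}=\hat Y_{\eta^2}+\Xi',\qquad D(\hat X_{\eta^2},\hat Y_{\eta^2})\le k_{\eta^2}-m .
\]
Here $\Xi$ consists of the endpoints of the quiet helpers and of the $m$ defects of $x$ in $\cQ$, and $\Xi'$ is defined in the same way for $y$.

\emph{Resampling.} Let $\cA'\in\cH$ be the event that $\cA$ occurs and every link has at least $pn/2$ quiet helpers. The latter condition holds w.o.p. The conditional law of $\Xi$ given $\cH$ can be turned into that of $\Xi'$ in at most $Cm/\eta$ moves, each of which shifts the target of one defect across one link. On $\cA'$, Fact \ref{fact:binomial} shows that each move changes the law by at most $(pn/2)^{-1/2}$. So the two conditional laws are at distance at most $\ell^CN^{-1/2}k$.

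On $\cA'$, let $\Xi''$ have the conditional law of $\Xi'$ and be maximally coupled with $\Xi$, given $\cH$. Put $Y':=\hat Y_{\eta^2}+\Xi''$ on $\cA'$, and $Y':=Y_{\eta^2}$ elsewhere. Since $\cA'\in\cH$, the law of $Y'$ is $P_{\eta^2}(y,\cdot)$. Put $X':=X_{\eta^2}$ and $\cE^c:=\cA'\cap\{\Xi''=\Xi\}$. The bound on $\bP(\cE)$ follows. On $\cE^c$ we have $D(X',Y')=D(\hat X_{\eta^2},\hat Y_{\eta^2})$, so
\[
\bE\big[D(X',Y');\cE^c\big]\le\bE\big[k_{\eta^2}-m;\cA\big]\le ke^{2\eta^2}-p^2m_0+N\bP(\cA^c).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hide}]
A \emph{round} consists of the coupling of Lemma \ref{lem:away} followed by that of Lemma \ref{lem:erase}, and lasts for time $u+\eta^2=O(\eta^2)$. Perform successive rounds. Given the past, each coordinate makes each step with the correct kernel. So each coordinate has the law of the bees observed at these times, and every term $q(\cdot)$ in the two lemmas has expectation at most $N^{-A}$.

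Let $\cE_j$ be the event that $\cE$ occurs in one of the first $j$ rounds. Let $D_j$ be the distance $D$ after $j$ rounds, and let $a_j:=\bE[D_j;\cE_j^c]$. The lemmas give
\begin{align*}
a_{j+1}&\le\Big[\big(e^{2\eta^2}-p^2\big)e^{2u}+\frac{p^2}4\Big]a_j+CN^{1-A}\le\Big(1-\frac{p^2}2\Big)a_j+CN^{1-A},\\
\bP(\cE_{j+1}\setminus\cE_j)&\le\ell^CN^{-1/2}a_j+2N^{-A}.
\end{align*}
Take $J:=\lceil2Ap^{-2}\ell\rceil$. Then $a_J\le CN^{1-A}$ and $\sum_{j<J}a_j\le Ca_0+CJN^{1-A}$. After $J$ rounds the configurations differ with probability at most
\[
\bP(\cE_J)+a_J\le\ell^CN^{-1/2}a_0+N^{2-A}.
\]
The elapsed time is $O(J\eta^2)<1$, and total variation distance does not increase with time.
\end{proof}

\subsection{The upper bounds}

\begin{prop}\label{prop:upper}
Fix $K$ and $A$. If $M(x)\le K$ and $0\le t\le A\ell$, then
\[
\|P_t(x,\cdot)-\pi\|\le\ell^C\sqrt N\,e^{-\gamma t}.
\]
\end{prop}

\begin{proof}
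The bound is trivial for $t\le T+1$. Otherwise, let $M(y)\le K$. Since $o\preceq y$, we can run the radial coupling from $(o,y)$ until time $t-1$. By Proposition \ref{prop:contract}, $\bE D(X_{t-1},Y_{t-1})\le\ell^CNe^{-\gamma t}$. By Proposition \ref{prop:edge}, this pair satisfies the hypothesis of Proposition \ref{prop:hide} with an arbitrarily large exponent. Hence
\[
\|P_t(o,\cdot)-P_t(y,\cdot)\|\le\ell^C\sqrt N\,e^{-\gamma t}.
\]
Integrate this over $y$ with respect to $\pi$. By Proposition \ref{prop:return}(b), $\pi(M>K)$ is smaller than any power of $1/N$, so the claim holds for $x=o$. The general case follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Apply Proposition \ref{prop:return} with the given $v$, with $\vartheta:=g/v$, and with $K:=2T_*$. Let $\tau$ be the first time in $\{0,T_*,2T_*,\dots\}$ at which $M(X_\tau)\le K$. By part (a), $\exp(gt+\vartheta M(X_t))$ is a supermartingale along these times until $\tau$. Therefore
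\[
\bE_ye^{g\tau}\le e^{\vartheta M(y)},\qquad \bE_ye^{g\tau}\le1+L(y)\qquad\text{for all }y,
\]
where the second bound uses that $\tau=0$ if $M(y)\le K$. Define
\[
\mathsf d(t):=\sup_{M(x)\le K}\|P_t(x,\cdot)-\pi\|,\qquad\Lambda(t):=\max\Big(1,\sup_{r\le t}e^{gr}\mathsf d(r)\Big).
\]
The strong Markov property at $\tau$ gives
\begin{equation}\label{eq:hit}
\|P_t(y,\cdot)-\pi\|\le\Lambda(t)\,e^{-gt}\,\bE_ye^{g\tau}\qquad\text{for all }y\text{ and }t.
\end{equation}
Let $s$ be the largest multiple of $T_*$ not exceeding $\ell/(\gamma-g)$. For $M(x)\le K$, put $\xi:=P_s(x,\cdot)-\pi$. Propositions \ref{prop:upper} and \ref{prop:return}(b) give
\[
|\xi|(1+L)\le2\,\mathsf d(s)+\bE_xL(X_s)+\pi(L)\le e^{-gs}.
\]
Since $\xi$ has total mass zero, $P_{s+t}(x,\cdot)-\pi=\int\xi(dy)\,(P_t(y,\cdot)-\pi)$. So \eqref{eq:hit} yields $\mathsf d(s+t)\le\Lambda(t)e^{-g(s+t)}$ for all $t\ge0$. By induction $\Lambda(t)\le\Lambda(s)$ for all $t$, and $\Lambda(s)\le\ell^C\sqrt N$ by Proposition \ref{prop:upper}. Inserting this in \eqref{eq:hit} proves the theorem.
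\end{proof}

\subsection{The distinguishing statistic}

Let $S(x):=x(\Psi_{R-\eta})$. This function is nondecreasing for $\preceq$, and it satisfies $|S|\le N$ and $|S(x)-S(y)|\le2D(x,y)$.

\begin{lem}\label{lem:var}
Fix $K$ and $A$. If $M(x)\le K$ and $t\le A\ell$, then $\Var_xS(X_t)\le\ell^CN$. Also $\Var_\pi S\le\ell^CN$.
\end{lem}

\begin{proof}
Two configurations which differ in one particle are comparable for $\preceq$, and can be paired with one unmatched pair. Moving one particle at a time, Proposition \ref{prop:contract} gives
\begin{equation}\label{eq:lip}
|P_sS(y)-P_sS(y')|\le\ell^Ce^{-\gamma s}D(y,y')\qquad\text{if }M(y),M(y')\le K\text{ and }s\le A\ell .
\end{equation}
Let $M(y)\le K$ and $s\le A\ell$. Under $\bP_y$, the variable $P_sS(X_{T_*})$ is a function of $N$ independent trees. Resampling one tree produces a second process, which together with $X$ forms a common-tree coupling with $k=1$. By Proposition \ref{prop:return}(b), both edges are at most $K$ at time $T_*$ w.o.p. The Efron--Stein inequality, \eqref{eq:yule} and \eqref{eq:lip} now give $\Var_yP_sS(X_{T_*})\le\ell^CN$. In the same way $\Var_yS(X_r)\le CN$ for $r\le T_*$.

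Decompose $S(X_t)$ into the increments of the martingale $P_{t-r}S(X_r)$ between the times $0,T_*,2T_*,\dots$ and $t$. There are at most $\ell^2$ increments. At the start of each one the edge is at most $K$ w.o.p., and each is bounded by $2N$. This proves the first claim. For the second, use Proposition \ref{prop:upper} to choose $t=O(\ell)$ with $\|P_t(o,\cdot)-\pi\|\le N^{-2}$.
\end{proof}

\begin{lem}\label{lem:mean}
Fix $K\ge\max(2T_*,R)$ and $A$. Let $o^*$ consist of $N$ particles at one point of norm $K$. For $T\le t\le A\ell$,
\[
\pi(S)-P_tS(o)\ge\ell^{-C}Ne^{-\gamma t},\qquad P_tS(o^*)-\pi(S)\ge\ell^{-C}Ne^{-\gamma t}.
\]
\end{lem}

\begin{proof}
For a radial coupling $X\preceq Y$, define
\[
H_\rho(t):=\bE\big[Y_t(\Psi_\rho)-X_t(\Psi_\rho)\big]=\int_0^\rho\psi_\rho(r)\,\bE\big[X_t(B(r))-Y_t(B(r))\big]\,dr .
\]
The integrand is nonnegative. Apply \eqref{eq:mart} and \eqref{eq:eigen} to both systems. The indicator in \eqref{eq:eigen} contributes at least as much to $Y$ as to $X$. The two edge terms cancel when $M(X_t)\ge\rho$, since then $M(Y_t)\ge\rho$ too. So for almost every $t$,
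\begin{equation}\label{eq:ode}
H_\rho'(t)\ge(1-\lambda_\rho)H_\rho(t)-2N\,\bP\big(M(X_t)<\rho\big).
\end{equation}
Note that $\lambda_{R-\eta}-1\le\gamma+C\eta$.

For the second claim, let $Y_0=o^*$, and let $X_0$ have law $\pi$ conditioned on $\{M\le K\}$. The conditioning event holds w.o.p. By Proposition \ref{prop:edge}, $X_0$ is dense w.o.p., so $H_{R-\eta}(0)\ge\ell^{-C}N$. By the same proposition, $M(X_t)\ge R-\eta$ w.o.p.\ for each $t$. Integrating \eqref{eq:ode} gives the claim.

For the first claim, let $X_0=o$ and let $Y$ be stationary. Let $\rho_0:=c_0\sqrt{t_0}$, where $c_0,t_0\in(0,1)$ depend only on $d$ and are chosen as follows. A BBM started from any $N$ points has, at time $t_0$, on average at most $CNc_0^d$ particles in $B(\rho_0)$. Fix $c_0$ so that this is at most $N/2$. By Fact \ref{fact:lln}, applied from time $t-t_0$, we have $M(X_t)>\rho_0$ w.o.p.\ for each $t\ge t_0$.

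Next follow one line of descent from each particle of $o$. There are on average $Nt_0$ deletions by time $t_0$, so
\[
\bE X_{t_0}(B(\rho_0/2))\ge N\,\bP(|\mathsf B_1|\le c_0/2)-Nt_0,
\]
where $\mathsf B$ is a standard Brownian motion. Stationarity and comparison with a BBM run for unit time give $\bE Y_{t_0}(B(\rho_0))\le CN\rho_0^d$. Thus for $t_0$ small enough we have $\rho_0\le R/2$ and $H_{\rho_0}(t_0)\ge cN$.

Integrating \eqref{eq:ode} with $\rho=\rho_0$ over $[t_0,T]$ gives $H_{\rho_0}(T)\ge\ell^{-C}N$. By \eqref{eq:psi}, $\psi_{R-\eta}\ge c\,\psi_{\rho_0}$, so also $H_{R-\eta}(T)\ge\ell^{-C}N$. Finally, integrate \eqref{eq:ode} with $\rho=R-\eta$ over $[T,t]$, using Proposition \ref{prop:edge}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:cutoff} and \ref{thm:far}}

\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
The upper bound follows from Proposition \ref{prop:upper}. For the lower bound, consider the event that $S$ lies below the midpoint of $P_tS(o)$ and $\pi(S)$. Lemmas \ref{lem:var} and \ref{lem:mean} and Chebyshev's inequality give
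\[
\|P_t(o,\cdot)-\pi\|\ge1-\ell^Ce^{2\gamma t}/N\qquad\text{for }T\le t\le\ell/\gamma .
\]
The right side tends to $1$ at $t=\ell/(2\gamma)-C'\log\ell$, if $C'=C'(d)$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:far}]
The upper bound follows from Theorem \ref{thm:uniform} on letting $g\uparrow\gamma$ and $v\uparrow\sqrt2$. For the lower bound, fix a small $a>0$. For those $N$ with $K_N\le a\ell$, Theorem \ref{thm:cutoff} gives the lower bound up to a factor $1-O(a)$. So assume $K_N>a\ell$.

Start all particles at one point of norm $K_N$, and let $t_1:=(1-a)K_N/\sqrt2$. Fix $K$ and $o^*$ as in Lemma \ref{lem:mean}. Comparison with a BBM gives
\[
\bE X_{t_1}(B(K))\le N\exp\Big(t_1-\frac{(K_N-K)^2}{2t_1}\Big)=O\big(Ne^{-\sqrt2aK_N}\big)=O\big(N^{1-\sqrt2a^2}\big).
\]
Let $x^*$ be obtained from $o^*$ by moving $k:=\lceil N^{1-a^2}\rceil$ particles to the origin. By Markov's inequality, $x^*\preceq X_{t_1}$ with probability tending to $1$.

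Put $s:=(1-a)\ell/(2\gamma)$. By Lemma \ref{lem:mean} and \eqref{eq:lip},
\[
P_sS(x^*)-\pi(S)\ge\big(\ell^{-C}N-\ell^Ck\big)e^{-\gamma s}\ge2N^{1/2+a/4}.
\]
By Lemma \ref{lem:var}, the set $\{S>\pi(S)+N^{1/2+a/4}\}$ has probability tending to $1$ under $P_s(x^*,\cdot)$, and to $0$ under $\pi$. This set is increasing for $\preceq$. So by the radial coupling it contains $X_{t_1+s}$ with probability tending to $1$. Hence $\tmix(\epsilon,K_N)\ge t_1+s$ for large $N$. Now let $a\downarrow0$.
\end{proof}

\section{Proofs of technical ingredients}\label{sec:tech}

In this section $\zeta:=\eta^{10}$ and $F_t(r):=X_t(B(r))/N$. By the \emph{profile} of a measure on $\R^d$ we mean the function giving the mass of $B(r)$.

\subsection{A lower bound on the profile}

Let $\mathsf w(s,r)$ be the probability that a Brownian motion started at norm $s$ lies in $B(r)$ at time $\zeta$. This is decreasing in $s$. For bounded $F$ define
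\[
GF(r):=\int_0^\infty F(s)\big(-\partial_s\mathsf w(s,r)\big)\,ds,\qquad\cG F:=e^\zeta\,G\min(F,e^{-2\zeta}).
\]
If $F$ is the profile of a measure, then $GF$ is the profile of its image under the heat flow for time $\zeta$. Both operators preserve order, and $\cG(F-b)\ge\cG F-e^\zeta b$ for constants $b\ge0$.

\begin{lem}\label{lem:hydro}
Uniformly over all starting configurations, w.o.p.\ $F_{n\zeta}\ge\cG^nF_0-\zeta$ for all integers $n\ge0$ with $n\zeta\le\sqrt\ell$.
\end{lem}

\begin{proof}
Keep the $\lfloor Ne^{-2\zeta}\rfloor$ innermost particles of $X_0$, and send the others to $\infty$. Run the radial coupling with this as the second configuration. Let $Z$ be the BBM generated by the particles which were kept. By Fact \ref{fact:lln}, w.o.p.\ $Z_\zeta$ has fewer than $N$ particles, and in that case $X_\zeta(B(r))\ge Z_\zeta(B(r))$ for all $r$.

The function $r\mapsto\bE Z_\zeta(B(r))$ is continuous, nondecreasing and at most $N$, and it is at least $N\cG F_0(r)-2$. Apply Fact \ref{fact:lln} at radii where it takes each of its positive integer values, and use monotonicity in between. This gives $F_\zeta\ge\cG F_0-N^{-1/4}$ w.o.p. Iterating by the Markov property, the error after $n$ steps is at most $ne^{n\zeta}N^{-1/4}\le\zeta$.
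\end{proof}

A small number of outlying particles is removed quickly.

\begin{lem}\label{lem:outliers}
Suppose that $x$ has at most $3\zeta N$ particles outside $B(\rho)$. Then w.o.p., uniformly in $x$ and $\rho$, we have $M(X_t)\le\rho+\eta^3$ for all $t\in[10\zeta,20\zeta]$.
\end{lem}

\begin{proof}
By Facts \ref{fact:lln} and \ref{fact:move} and the Poisson tail bound, the following three events hold w.o.p.
\begin{itemize}
\item The trees rooted outside $B(\rho)$ have at most $4\zeta N$ particles at time $10\zeta$.
\item There are at least $5\zeta N$ deletions by time $10\zeta$.
\item No ancestral line moves further than $b:=\sqrt{20\zeta}\,\ell$ from its root by time $20\zeta$.
\end{itemize}
The first two imply that some deletion before time $10\zeta$ removes a particle whose root is in $B(\rho)$. At that moment the edge is at most $\rho+b$. Until time $20\zeta$ it then remains at most $\rho+3b\le\rho+\eta^3$.
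\end{proof}

\subsection{Proof of Proposition \ref{prop:return}}

Choose $w\in(v,\sqrt2)$, and then $\rho$ with $R^2/\rho^2+w^2/2\le1$. Let $T_*:=(2\rho+2)/(w-v)$. Given $K\ge2T_*$ and $x$, put $K':=\max(M(x),K)$. We first show that
\begin{equation}\label{eq:ballistic}
M(X_{T_*})\le K'-vT_*-1\qquad\text{w.o.p., uniformly in }x.
\end{equation}

Let $e_1$ be the first coordinate vector and let $c_t:=(K'+\rho-wt)e_1$. Let $\mu_t$ be the probability measure with density proportional to $U_\rho(z-c_t)e^{w\,e_1\cdot(z-c_t)}$. Direct differentiation shows that $e^{-(R^2/\rho^2+w^2/2)t}\mu_t$ solves the heat equation inside the moving ball $c_t+B(\rho)$, and it vanishes on the boundary. It is therefore the law of a Brownian motion killed on leaving this ball. So the profiles $I_t$ of $\mu_t$ satisfy $GI_t\ge e^{-\zeta}I_{t+\zeta}$, and hence
\[
\cG\big(e^{-2\zeta}I_t\big)\ge e^{-2\zeta}I_{t+\zeta}.
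\]
Since $\mu_0$ gives no mass to $B(K')$, we have $F_0\ge I_0$. Take $t\in\zeta\N$ with $T_*-t\in[10\zeta,20\zeta]$. By Lemma \ref{lem:hydro}, $F_t\ge e^{-2\zeta}I_t-\zeta$ w.o.p. As $wt\le K'$, the measure $\mu_t$ is supported in $B(K'+2\rho-wt)$. So w.o.p.\ at most $3\zeta N$ particles of $X_t$ lie outside this ball. Lemma \ref{lem:outliers} and the choice of $T_*$ give \eqref{eq:ballistic}.

Comparison with a BBM shows that $\bE_xe^{2\vartheta(M(X_{T_*})-M(x))}=O(N)$, uniformly in $x$. By the Cauchy--Schwarz inequality, the event that \eqref{eq:ballistic} fails contributes at most $N^{-A}e^{\vartheta M(x)}$ to $\bE_xe^{\vartheta M(X_{T_*})}$, for any fixed $A$. This proves (a).

If $M(x)\le K$, then $L(X_{T_*})=0$ on the event \eqref{eq:ballistic}. Combining this with (a), for every $A$ we get
\[
P_{T_*}L\le e^{-\vartheta vT_*}L+N^{-A}.
\]
Iterating, and adjusting $A$, gives the first claim in (b). For the second, apply the convergence $P_{nT_*}(o,\cdot)\to\pi$ to $\min(L,j)$, and let $j\to\infty$.\qed

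\subsection{Proof of Proposition \ref{prop:edge}}

The claim about $\pi$ follows from the claim about $\bE_x$ by letting $t\to\infty$. By Proposition \ref{prop:return}(b) and the Markov property, it is enough to treat $t\in[T,T+T_*]$. Let $\mathcal T:=\zeta\N\cap[T-2,T+T_*+2]$. Let $V_\rho$ be the profile of $U_\rho$, and put $V:=V_R$.

\medskip\noindent\emph{Step 1: the profile is at least $V-C\zeta$.}
Brownian motion started from $U_\rho$ and killed on leaving $B(\rho)$ has density $e^{-sR^2/\rho^2}U_\rho$ at time $s$. So $GV_\rho\ge e^{-\zeta R^2/\rho^2}V_\rho$. Since $V_\rho\le1$, for $a>0$ this gives
\begin{equation}\label{eq:grow}
F\ge aV_\rho\quad\Longrightarrow\quad\cG F\ge\min(a,e^{-2\zeta})\,e^{\zeta(1-R^2/\rho^2)}\,V_\rho .
\end{equation}
Because $U_R$ is radially decreasing, we also have
\begin{equation}\label{eq:scale}
V_\rho\ge(\rho'/\rho)^d\,V_{\rho'}\qquad\text{for }\rho'\le\rho .
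\end{equation}
Let $\rho_j:=R(1+2^{-j})$, so that $1-R^2/\rho_j^2\ge\frac34\,2^{-j}$ for $j\ge0$. Let $J$ satisfy $2^{-J}\in[\zeta,2\zeta)$. We count one application of $\cG$ as time $\zeta$.

We have $\cG^nF_0\ge\frac12G^n\one_{[K,\infty)}$. When $n\zeta\in[1,2]$, the right side is at least a constant times $\min(r,1)^d$. It is therefore at least $a_KV_{\rho_0}$ for some $a_K>0$. By \eqref{eq:grow}, the iterates exceed $e^{-2\zeta}V_{\rho_0}$ after a time depending only on $K$ and $d$.

Suppose that an iterate exceeds $e^{-2\zeta}V_{\rho_j}$. By \eqref{eq:scale} it exceeds $e^{-2\zeta}e^{-d2^{-j}}V_{\rho_{j+1}}$. By \eqref{eq:grow}, from at most $3d$ time units later onwards, the iterates exceed $e^{-2\zeta}V_{\rho_{j+1}}$.

Since $J\le C\log\log N$, we may choose $C_0(d)$ so that $\cG^nF_0\ge e^{-2\zeta}V_{\rho_J}$ whenever $n\zeta\ge T-2$. Lemma \ref{lem:hydro} and \eqref{eq:scale} now show that w.o.p.
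\begin{equation}\label{eq:profile}
F_s\ge V_{\rho_J}-3\zeta\ge V-C\zeta\qquad\text{for all }s\in\mathcal T .
\end{equation}

\medskip\noindent\emph{Step 2: the edge is not too large.}
By \eqref{eq:profile}, at each time in $\mathcal T$ at most $3\zeta N$ particles lie outside $B(\rho_J)$. Apply Lemma \ref{lem:outliers} from each such time. W.o.p.\ the edge is at most $\rho_J+\eta^3\le R+\eta$ throughout $[T-1,T+T_*+1]$.

\medskip\noindent\emph{Step 3: the edge is not too small.}
Write $\Psi=\Psi_R$ and $\psi=\psi_R$. Green's identity on $B(R)$ gives $\int(\frac12\Delta\Psi+\Psi)U_R=\Psi(R)$. By \eqref{eq:eigen}, this says $\Psi(R)=-\gamma\int\Psi U_R$. Define
\[
\Theta_s:=\frac{X_s(\Psi)}N-\int\Psi U_R=\int_0^R\psi(r)\big(V(r)-F_s(r)\big)\,dr .
\]
By \eqref{eq:eigen}, $\frac12\Delta\Psi+\Psi\ge-\gamma\Psi$. Also $\Psi\le\Psi(R)$. So \eqref{eq:mart} gives
\[
d\Theta_s\ge-\gamma\Theta_s\,ds+d\mathcal M_s,
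\]
where $\mathcal M$ is a martingale with jumps at most $2/N$ and $\langle\mathcal M\rangle_s\le Cs/N$. By Bernstein's inequality for martingales, $\sup_{s\le\ell}|\mathcal M_s|\le N^{-1/3}$ w.o.p. On that event, integration by parts yields
\[
\Theta_s\ge-2e^{-\gamma s}-2N^{-1/3}\ge-\zeta\qquad\text{for }s\in\mathcal T,
\]
provided $C_0$ is large enough. Together with \eqref{eq:profile}, this gives
\[
\int_0^R\psi\,(F_s-V)^+\,dr\le C\zeta .
\]

Suppose that $M(X_s)\le R-\eta/2$. Then $F_s=1$ on $[R-\eta/2,R]$. On this interval $1-V(r)\ge c(R-r)^2$ and $\psi(r)\ge c(R-r)$, so the integral is at least $c\eta^4$. This is impossible, as $\zeta=\eta^{10}$. Thus w.o.p.\ $M(X_s)>R-\eta/2$ for all $s\in\mathcal T$.

By Fact \ref{fact:move}, w.o.p.\ no ancestral line has oscillation more than $\eta^3$ between consecutive times of $\mathcal T$. If the edge fell below $R-\eta$ at an intermediate time, it would still be below $R-\eta/2$ at the next time of $\mathcal T$. Hence w.o.p.\ the edge is at least $R-\eta$ throughout $[T-1,T+T_*+1]$.

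\medskip\noindent\emph{Step 4: density.}
Fix $t\in[T,T+T_*]$, and choose $s\in\mathcal T$ with $t-s\in[1/2,1]$. By \eqref{eq:profile}, w.o.p.\ at least $cN$ particles of $X_s$ lie in $B(R/2)$. By Hopf's lemma and scaling, the Dirichlet heat kernel of $B(R-\eta)$ from $B(R/2)$ to a point $z$, at times in $[1/2,1]$, is at least $c(R-\eta-|z|)$.

Every cube $Q\in\cC$ lies in $B(R-2\eta)$. So independently for each of these $cN$ particles, with probability at least $c\eta^{d+1}$, its tree does not branch during $[s,t]$, stays in the interior of $B(R-\eta)$, and ends in $Q$. By a Chernoff bound, w.o.p.\ at least $\eta^{d+2}N$ of them do so. By Step 3, none of these is deleted. A union bound over $\cC$ shows that $X_t$ is dense w.o.p. With Steps 2 and 3, this proves the proposition.\qed

\section{Open questions}\label{sec:open}

\begin{itemize}
\item Do the barycentric bees of \cite{ALT}, seen from their barycenter and started with bounded diameter, have a cutoff at $\log N/(2\gamma_d)$? Two features of our proof fail there. The radial order is not preserved. Also, a single defect moves the barycenter, so it can change which of two shared particles is deleted, and quiet particles are no longer without influence.

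\item We expect the cutoff window to be bounded and the profile to be Gaussian. One obstacle is that radial pairs turn into angular pairs and both types decay at the same rate. A count of unmatched pairs should therefore lose a factor of order $t$, which could only be recovered through cancellation between their orientations.

\item What is the mixing time of the one-dimensional $N$-BBM of \cite{Mai}, seen from its leftmost particle? The leading edge of that system contains few particles, so defects there cannot be hidden by the method of Section \ref{sub:hiding}.
\end{itemize}

\section{Appendix}

In the first two facts, $W$ is a BBM without selection started from at most $N$ points, and $0<t\le1$. The bounds are uniform in $t$ and in the starting points.

\begin{fact}\label{fact:lln}
Uniformly over Borel sets $E$, w.o.p.\ $|W_t(E)-\bE W_t(E)|\le N^{2/3}$.
\end{fact}

\begin{proof}
The trees contribute independently, and each contribution is bounded by a geometric variable of mean at most $e$. Truncate the contributions at $\ell^2$. W.o.p.\ this does not change the sum, and it changes the mean by $o(1)$. Now apply Hoeffding's inequality.
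\end{proof}

\begin{fact}\label{fact:move}
W.o.p., no ancestral line of $W$ moves further than $\sqrt t\,\ell$ from its root during $[0,t]$.
\end{fact}

\begin{proof}
By the many-to-one formula and the reflection principle, the expected number of such lines is at most $Ne\cdot2d\,e^{-\ell^2/(2d)}$.
\end{proof}

\begin{fact}\label{fact:binomial}
Let $Q,Q'$ be disjoint sets of equal, finite and positive volume. Consider a point measure made of $n\ge1$ points uniform on $Q\cup Q'$, one point uniform on $Q$, and any further random points, these $n+2$ ingredients being independent. Replacing the point uniform on $Q$ by one uniform on $Q'$ changes the law of the point measure by at most $n^{-1/2}$ in total variation.
\end{fact}

\begin{proof}
Adding independent points cannot increase the distance, so we may omit the further points. In both cases, given the number $j$ of points in $Q$, the measure consists of $j$ independent uniform points of $Q$ and $n+1-j$ independent uniform points of $Q'$. The law of $j$ changes from that of $1+\mathrm{Bin}(n,1/2)$ to that of $\mathrm{Bin}(n,1/2)$. By unimodality, the distance between these laws equals the largest binomial probability, which is at most $n^{-1/2}$.
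\end{proof}

\end{document}
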